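\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{url,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Sym}{Sym}
\def\Mbar{{\overline{M}}}
\def\cO{{\mathcal{O}}}
\def\cK{{\mathcal{K}}}
\def\cS{{\mathcal{S}}}
\def\cT{{\mathcal{T}}}
\def\QQ{{\mathbb{Q}}}
\def\ZZ{{\mathbb{Z}}}

\title{Products of Linear Forms\\{\tiny and}\\de Rham Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\pagestyle{plain}
\begin{abstract}
  We study logarithmic differential forms that are divisible by a
  product of linear forms with fractional exponents. For generic
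  exponents in characteristic zero, such forms exist only in the top
  degree. The main theorem is that this fails in every positive
  characteristic, already for the arrangement of a complete graph. As
  a consequence, the logarithmic de Rham complex of $\Mbar_{0,N}$ in
  characteristic $p$ is decomposable if and only if $N\le p+3$, and the
  ordinary de Rham complex of $\Mbar_{0,N}$ is not decomposable once
  $N\ge\binom{p+4}{2}$. The decomposability question of Deligne and
  Illusie therefore has a negative answer for the moduli space of
  stable rational curves.
\end{abstract}

\maketitle

\section{Introduction and Statement of the Theorem}
Let $V$ be an $\ell$-dimensional vector space over a field $K$, and let
$\Delta=(\alpha_1,\dots,\alpha_n)$ be linear forms that span $V^*$ and
define a simple connected matroid. Berget \cite{berget} showed that
the span of the products $\prod_{i\in S}\alpha_i$ has a bigraded
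Hilbert series given by the Tutte polynomial $T(\Delta;x,y)$, whatever
the characteristic of $K$. This independence of the field now has a
geometric explanation. Spaces of this kind are spaces of sections on
wonderful compactifications, and the vanishing theorems that compute
them hold over every field; see \cite{crowley-larson,efl,liu}. We ask
whether the same is true when the exponents in the products are
allowed to be fractions.

Let $U\subset\mathbb{P}(V)$ be the complement of the hyperplanes
$\ker\alpha_i$, and let $Y$ be its minimal wonderful compactification
\cite{dcp}. The boundary $D=Y-U$ has simple normal crossings, with one
component $D_X$ for each nonempty proper connected flat $X$. Suppose
that $\lambda\in\QQ^n$ has sum zero, and write
$\lambda(X)=\sum_{i\in X}\lambda_i$. The formal product
$\alpha^\lambda=\prod_i\alpha_i^{\lambda_i}$ has the $\QQ$-divisor
$D_\lambda=\sum_X\lambda(X)D_X$. Define
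\[
P^j(\Delta,\lambda)=H^0\bigl(Y,\Omega^j_Y(\log D)(-\lceil
D_\lambda\rceil)\bigr),
\]
the space of $j$-forms $\eta$ on $U$ such that $\eta/\alpha^\lambda$
has at worst logarithmic poles.

For integral $\lambda$ this is $\alpha^\lambda$ times a graded piece
of the reduced Orlik--Solomon algebra, over any field \cite{liu}. Hence
\[
\sum_j \dim P^j(\Delta,\lambda)\,t^j=\frac{t^\ell\,T(\Delta;1+1/t,0)}{1+t}
\]
(compare \cite{orlik-terao} and \cite[Corollary~3.3]{berget}). At the
other extreme, call $\lambda$ \emph{generic} if no $\lambda(X)$ is an
integer. In characteristic zero, Hodge theory \cite{ev} gives
\begin{align}\label{eq:vanishing}
  P^j(\Delta,\lambda)=0\qquad\text{for all generic $\lambda$ and all
    $j<\ell-1$.}
\end{align}

Vanishing theorems for $\QQ$-divisors are known to fail for
configurations, such as the Fano plane, that exist only in positive
characteristic \cite{cascini-tanaka}. One expects better of a regular
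matroid. Let $\Delta_k$ consist of the forms $z_a-z_b$,
$1\le a<b\le k$, on $K^k/K(1,\dots,1)$. Its matroid is that of the
complete graph, and its wonderful compactification $Y_k$ is the moduli
space $\Mbar_{0,k+1}$, of dimension $k-2$. Our main result is that
\eqref{eq:vanishing} fails for $\Delta_k$ at every prime.

\begin{theorem}\label{thm:main}
  Let $K$ have characteristic $p>0$ and let $k\ge p+3$. For every
  integer $r$ with $1\le r\le (k-2)/(p+1)$ there is a generic $\lambda$
  such that
  \[
  P^{k-2-r}(\Delta_k,\lambda)\neq0.
  \]
\end{theorem}

The bound $k\ge p+3$ is sharp (Corollary~\ref{cor:sharp}). To state the
principal consequence, let $K$ be perfect of characteristic $p$ and let
$F$ be the absolute Frobenius. For a smooth variety $Y$ with a simple
normal crossings divisor $D$, possibly empty, the Cartier isomorphism
identifies the $j$-th cohomology sheaf of $F_*\Omega^\bullet_Y(\log D)$
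with $\Omega^j_Y(\log D)$. The complex is \emph{decomposable} if
\[
F_*\Omega^\bullet_Y(\log D)\cong\bigoplus_j\Omega^j_Y(\log D)[-j]
\]
in the derived category of $\cO_Y$-modules. Deligne and Illusie
\cite{di} proved that this holds if $(Y,D)$ lifts to $W_2(K)$ and
$\dim Y\le p$, and they asked whether the bound on the dimension is
needed.

\begin{theorem}\label{thm:derham}
  Let $K$ be a perfect field of characteristic $p>0$.
  \begin{enumerate}
  \item[(a)] The de Rham complex of $\Mbar_{0,N}$ with logarithmic
    poles along the boundary is decomposable if and only if
    $N\le p+3$.
  \item[(b)] The ordinary de Rham complex of $\Mbar_{0,N}$ is not
    decomposable if $N\ge\binom{p+4}{2}$.
  \end{enumerate}
\end{theorem}

The closest earlier work is that of Petrov \cite{petrov}, who first
answered the question of Deligne and Illusie. He constructed liftable
counterexamples of dimension $p+1$ by means of group cohomology.
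Criteria for decomposability are studied by Ishizuka and Yoshikawa
\cite{iy}. What is new in Theorem~\ref{thm:derham} is where the
failure occurs. The space $\Mbar_{0,N}$ is smooth and projective over
$\ZZ$, it is obtained from a projective space by blowing up linear
subspaces, and a single $N$ serves for all primes up to about
$\sqrt{2N}$. The proof does not use \cite{petrov}. It rests on one
differential form, which is written down in \eqref{eq:eta}.

Part of our motivation is the permanent conjecture of Alon, Linial and
Meshulam \cite{alm}. It predicts that if $\Delta$ is a union of $p$
bases over $\mathbb{F}_p$, then the products $\prod_{i\in S}\alpha_i$
span $\Sym(V^*)$ modulo the $p$-th powers of the variables. For recent
progress with $2(p-1)$ bases see \cite{abc}. The conjecture asks that
a certain Cartier operator be nonzero, so one may hope to approach it
by decomposing a de Rham complex. We neither prove nor disprove it.
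Theorem~\ref{thm:derham} shows that such a decomposition is
unavailable in high dimension, even for graphs.

Section~\ref{sec:ex} fixes coordinates and works out the case $p=2$.
In Section~\ref{sec:cor} we deduce Theorem~\ref{thm:derham}(a) and
some other corollaries from Theorem~\ref{thm:main}.
Section~\ref{sec:poles} deduces Theorem~\ref{thm:derham}(b), by trading
logarithmic poles for extra marked points. Theorem~\ref{thm:main} is
proved in Section~\ref{sec:proof}.

\section{An Example}\label{sec:ex}
We first recall the geometry of $Y_k=\Mbar_{0,k+1}$, which is the same
over every field \cite{keel,knudsen}. The marked points are
$z_1,\dots,z_k$ and $\infty$. The components of the boundary are the
divisors $D_S$, where $S\subset\{1,\dots,k\}$ and $2\le|S|\le k-1$.
Along $D_S$ the points indexed by $S$ collide. Two components $D_S$ and
$D_{S'}$ meet if and only if $S$ and $S'$ are nested or disjoint. If
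$\pi:Y_{k+m}\to Y_k$ forgets $z_{k+1},\dots,z_{k+m}$, then
\begin{align}\label{eq:pullback}
  \pi^*D_S=\sum_{W\subset\{k+1,\dots,k+m\}}D_{S\cup W}.
\end{align}

Write $\ord_S$ for the order along $D_S$. A rational differential form
is always regarded as a rational section of $\Omega^j(\log D)$ when
its order is taken. Thus $d\rho$ has order one if $\rho$ is a local
equation for $D_S$. For a rational vector field $\theta$, put
\[
\ord_S\theta=\min_{c\ne d}\ \ord_S\frac{\theta(z_c-z_d)}{z_c-z_d}.
\]
This refers to a normalization as in the next lemma.

\begin{lemma}\label{lem:orders}
  Normalize so that $z_a=0$ and $z_b=1$, where $b\notin S$.
  \begin{enumerate}
  \item[(a)] The order of $z_c-z_d$ along $D_S$ is $1$ if $c,d\in S$,
    and is $0$ otherwise.
  \item[(b)] The order of $\bigwedge_{c\ne a,b}dz_c$ along $D_S$ is
    $|S|-1$.
  \item[(c)] For every form $\beta$, the contraction of $\beta$ with
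    $\theta$ satisfies
    $\ord_S(\iota_\theta\beta)\ge\ord_S\theta+\ord_S\beta$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Pick distinct $s,s'\in S$, with $s=a$ if $a\in S$. Write
  $z_c=z_s+\rho\zeta_c$ for $c\in S$, where $\zeta_s=0$ and
  $\zeta_{s'}=1$. At the generic point of $D_S$, coordinates are given
  by $\rho$, the nonconstant $\zeta_c$, and the nonconstant $z_c$ with
  $c=s$ or $c\notin S$. The equation of $D_S$ is $\rho=0$. This gives
  (a) and (b). Each coordinate is a ratio of differences $z_c-z_d$, so
  the forms $\dlog(z_c-z_d)$ generate $\Omega^1(\log D)$ at that
  point. This gives (c).
\end{proof}

We will call the first three points $0,1,t$. Put
\[
\tau=t(t-1),\qquad Q(y)=y(y-1)(y-t),
\]
and define
\begin{align}\label{eq:G}
  G(y,y')=\frac{y(y-1)(t-y')}{y-y'}=y(y-1)-\frac{Q(y)}{y-y'},\qquad
  \omega(y,y')=dy-G(y,y')\frac{dt}{\tau}.
\end{align}

\begin{example}\label{ex:two}
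  Take $k=5$, with points $0,1,t,y_1,y_2$, and let
  $\eta=\omega(y_1,y_2)\wedge\omega(y_2,y_1)$. Near a general point of
  the hyperplane $y_1=y_2$,
  \[
  \eta=\frac{Q(y_1)}{\tau}\,dt\wedge\frac{dy_1+dy_2}{y_1-y_2}
  +(\text{a regular form}).
  \]
  This pole is logarithmic exactly when $K$ has characteristic two.
  Assume that it does. The computation in Section~\ref{sec:proof} shows
  that
  \[
  \tau^{1/3}\,Q(y_1)^{-1/2}Q(y_2)^{-1/2}\,\eta
  \]
  has order at least zero along all $25$ boundary divisors of
  $\Mbar_{0,6}$, and positive order along all but five of them. These
  five are the divisors where $y_1$ and $y_2$ collide, either alone or
  at one of $0,1,t,\infty$. The function
  \[
  \frac{(y_1-y_2)^{12}\,\tau^2}{Q(y_1)^3\,Q(y_2)^3}
  \]
  vanishes along all five. Multiplying by a small positive power of it
  makes all $25$ orders positive, and so
  $\eta\in P^2(\Delta_5,\lambda)$ for a generic $\lambda$.
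\end{example}

\section{Vanishing Theorems}\label{sec:cor}
The link between \eqref{eq:vanishing} and the de Rham complex is the
argument of Deligne, Illusie and Raynaud \cite{di}, in the form that
Hara \cite{hara} gave it for $\QQ$-divisors. We include the proof
because we assume only decomposability.

\begin{proposition}\label{prop:vanishing}
  Let $K$ be perfect of characteristic $p$. If
  $F_*\Omega^\bullet_Y(\log D)$ is decomposable, then
  \eqref{eq:vanishing} holds.
\end{proposition}
\begin{proof}
  Since $U$ has trivial Picard group, some ample divisor $A_0$ is
  supported on $D$. A multiple of $D_\lambda$ is principal, so
  $A=D_\lambda+\epsilon A_0$ is ample for rational $\epsilon>0$. As
  $\lambda$ is generic, $\lceil A\rceil=\lceil D_\lambda\rceil$ for
  small $\epsilon$. Put $A_e=\lceil p^eA\rceil$ and
  \[
  h_s(e)=\sum_{i+j=s}\dim H^i\bigl(Y,\Omega^j_Y(\log D)(-A_e)\bigr).
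  \]
  By decomposability and the projection formula, $h_s(e)$ is the
  dimension of the $s$-th hypercohomology of
  $\Omega^\bullet_Y(\log D)(-pA_e)$.

  We have $0\le pA_e-A_{e+1}\le(p-1)D$, so the inclusion of this complex
  in $\Omega^\bullet_Y(\log D)(-A_{e+1})$ is a quasi-isomorphism.
  Indeed, in \'etale coordinates the quotient is a sum of Koszul
  complexes, indexed by monomials having some exponent prime to $p$,
  and these are exact. The Hodge spectral sequence of the larger
  complex now gives $h_s(e)\le h_s(e+1)$.

  Up to finitely many correction terms, the $A_e$ are growing multiples
  of one ample divisor. By Serre vanishing and duality, $h_s(e)=0$ for
  $s<\dim Y$ and $e$ large. Hence $h_s(0)=0$ for $s<\dim Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:derham}(a)]
  The pair $(\Mbar_{0,N},D)$ lifts to $W_2(K)$ and has dimension $N-3$.
  If $N-3\le p$, its de Rham complex is decomposable by the logarithmic
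  form of the theorem of Deligne and Illusie (\cite[\S4.2]{di},
  \cite[\S10]{ev}). If $N\ge p+4$, apply Theorem~\ref{thm:main} with
  $k=N-1$ and $r=1$, and then Proposition~\ref{prop:vanishing}.
\end{proof}

\begin{corollary}\label{cor:sharp}
  The vanishing \eqref{eq:vanishing} holds for $\Delta_k$ if and only
  if the characteristic of $K$ is zero or at least $k-2$.
\end{corollary}
\begin{proof}
  The spaces commute with field extension, so we may take $K$ perfect.
  In positive characteristic use Theorems~\ref{thm:main}
  and~\ref{thm:derham}(a) and Proposition~\ref{prop:vanishing}.
  Characteristic zero follows from large characteristic by
  semicontinuity over $\ZZ$.
\end{proof}

In particular, $\dim P^j(\Delta,\lambda)$ is not determined by
$\lambda$ and the matroid, even among regular matroids. The next
statement includes the failure of Bogomolov--Sommese vanishing, which
in characteristic zero forbids a big line bundle in $\Omega^j(\log D)$
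for $j<\dim Y$.

\begin{corollary}
  Let $p,k,r,\lambda$ be as in Theorem~\ref{thm:main}, and put
  $j=k-2-r$. In characteristic $p$ the sheaf $\Omega^j(\log D)$ on
  $\Mbar_{0,k+1}$ contains a big line bundle. Over $\ZZ$, the group
  $H^1\bigl(\Mbar_{0,k+1},\Omega^j(\log D)(-\lceil
  D_\lambda\rceil)\bigr)$ has nonzero $p$-torsion.
\end{corollary}
\begin{proof}
  The divisor $\lceil D_\lambda\rceil=\lceil A\rceil$ is the sum of an
  ample and an effective $\QQ$-divisor, so it is big. Over $\ZZ$ the
  group $H^0$ vanishes, as it does over $\QQ$. So the $p$-torsion of
  $H^1$ is the space $P^j(\Delta_k,\lambda)$ over $\mathbb{F}_p$.
\end{proof}

\section{Removing the Logarithmic Poles}\label{sec:poles}
In this section $K$ is perfect of characteristic $p$.
Theorem~\ref{thm:derham}(b) follows from part (a) and the next result,
applied with $k=p+3$, because $k+\binom k2=\binom{k+1}2$.

\begin{theorem}\label{thm:poles}
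  Let $m\ge\binom k2-1$, $Y=Y_k$ and $Y'=Y_{k+m}$. If
  $F_*\Omega^\bullet_{Y'}$ is decomposable, then so is
  $F_*\Omega^\bullet_Y(\log D)$.
\end{theorem}

The idea is that the equation of a boundary divisor factors as $uv$ on
the universal curve. A logarithmic pole on the base thus becomes a sum
of two poles, each on one side of a node. Allowing a pole on only one
side does not change the cohomology of the structure sheaf.

We begin with notation. Sort the divisors $D_S$ of $Y$ into classes by
the pair $(\min S,|S|)$. There are $\binom k2-1$ classes. Two sets in
one class are neither nested nor disjoint, so their divisors do not
meet. Adding empty classes if necessary, write $D=D_1+\dots+D_m$, where
$D_i$ is the sum of the $i$-th class. Choose an index $a_i$ lying in
all sets of that class.

Let $c:Y_{k+1}\to Y$ be the universal curve, and let $H_i$ be the sum of
its two sections $z_{k+1}=z_{a_i}$ and $z_{k+1}=\infty$. By
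\eqref{eq:pullback},
\[
c^*D_i=B_i^++B_i^-,\qquad B_i^+=\sum_S D_{S\cup\{k+1\}},\qquad
B_i^-=\sum_S D_S,
\]
where $S$ runs over the $i$-th class. Consider the complex
\[
\cK_i=\bigl[\cO\xrightarrow{(1,-1)}\cO(B_i^+)\oplus\cO(B_i^-)\bigr]
\]
in degrees $-1$ and $0$, with the map $\iota_i=(1,0):\cO\to\cK_i$. This
map is a quasi-isomorphism over $U=Y-D$. Let
$\delta_i\in H^1(Y_{k+1},\cO(-H_i))$ be the coboundary of the function
that is $1$ on the first section and $0$ on the second.

\begin{lemma}\label{lem:extend}
  There is a morphism $\gamma_i:\cK_i\to\cO(-H_i)[1]$ in the derived
  category such that $\gamma_i\circ\iota_i=\delta_i$.
\end{lemma}
\begin{proof}
  The cone of $\iota_i$ is the direct sum of the sheaves $\cO(B)/\cO$
  for $B=B_i^\pm$. The obstruction therefore lies in the groups
  \[
  \operatorname{Ext}^2\bigl(\cO(B)/\cO,\cO(-H_i)\bigr)
  =H^1\bigl(B,\cO_B(-H_i)\bigr).
  \]
  Now $B\to D_i$ is a family of connected nodal curves of genus zero.
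  Since $a_i\in S$ for all $S$ in the class, the first section of $H_i$
  meets only $B_i^+$ and the second meets only $B_i^-$. So $H_i$ cuts
  each fiber of $B$ in one smooth point, and $Rc_*\cO_B(-H_i)=0$.
\end{proof}

Let $\pi:Y'\to Y$ forget the $m$ new points, and let
$\pi_i:Y'\to Y_{k+1}$ forget all of them but $z_{k+i}$. Put
\[
E_i^\pm=\pi_i^*B_i^\pm,\qquad H=\sum_i\pi_i^*H_i,\qquad
\cK=\bigotimes_i\pi_i^*\cK_i .
\]
By \eqref{eq:pullback}, the $2m$ divisors $E_i^\pm$ are reduced, they
have no common components, and their sum $\pi^*D$ has simple normal
crossings. For $\sigma\in\{0,+,-\}^m$ let
$E_\sigma=\sum_{\sigma_i\ne0}E_i^{\sigma_i}$. Then $\cK$ is the total
complex of the sheaves $\cO(E_\sigma)$ and their inclusions, with
$\cO(E_\sigma)$ in degree $-|\{i:\sigma_i=0\}|$. Let $\cT^j$ be the
total complex formed in the same way from the sheaves
$\Omega^j_{Y'}(\log E_\sigma)$, and let $\cS^j$ be the sum of these
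sheaves inside $\Omega^j_{Y'}(\log\pi^*D)$.

\begin{lemma}\label{lem:resolve}
  The sum map $\cT^j\to\cS^j$ is a quasi-isomorphism, and $\cS^j$
  contains the pullback of every local section of
  $\Omega^j_Y(\log D)$.
\end{lemma}
\begin{proof}
  In \'etale coordinates adapted to $\pi^*D$, all of the sheaves come by
  flat pullback from modules spanned by monomial forms. We may
  therefore check exactness one monomial form at a time. The part of
  $\cT^j$ belonging to a monomial form is a tensor product of $m$
  complexes. The $i$-th is $K\to K^2$ if the form has no pole on
  $E_i^++E_i^-$. It is $K$ if the form has poles on exactly one of
  $E_i^\pm$, and it is zero if the form has poles on both. The product
  has cohomology $K$ in degree zero if the form lies in $\cS^j$, and is
  zero otherwise.

  For the second claim, recall that $D_i$ is smooth. A local equation
  $f_i$ pulls back to $u_iv_i$, where $u_i$ and $v_i$ are local
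  equations of $E_i^+$ and $E_i^-$. Substitute
  $\dlog f_i=\dlog u_i+\dlog v_i$ in a wedge product of distinct
  $\dlog f_i$ and expand. Each term lies in one of the sheaves
  $\Omega^\bullet_{Y'}(\log E_\sigma)$.
\end{proof}

\begin{lemma}\label{lem:trace}
  For each $j$ there is a morphism
  \[
  \rho_j:R\pi_*(\Omega^j_{Y'}\otimes\cK)\to\Omega^j_Y(\log D)
  \]
  which over $U$, where $\cK\cong\cO$, takes $\pi^*\beta$ to $\beta$.
\end{lemma}
\begin{proof}
  Put $d=\dim Y$, and let $\omega_\pi$ be the relative canonical
  bundle. Normalize so that $z_1=0$ and $z_2=1$, and let
  $\xi=\bigwedge_{i=1}^m\dlog(z_{k+i}-z_{a_i})$. This form is
  logarithmic, with poles contained in $\pi^*D+H$. So the rule
  $\beta\mapsto(\beta'\mapsto\beta\wedge\beta'\wedge\xi)$ defines a map
  \begin{align}\label{eq:wedge}
    \Omega^j_{Y'}(-H)\to
    \mathcal{H}om\bigl(\pi^*\Omega^{d-j}_Y(\log D),\omega_{Y'}(\pi^*D)\bigr)
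    =\pi^*\Omega^j_Y(\log D)\otimes\omega_\pi .
  \end{align}
  Lemma~\ref{lem:extend} gives
  $\bigotimes_i\pi_i^*\gamma_i:\cK\to\cO(-H)[m]$. Tensor it with
  $\Omega^j_{Y'}$, compose with \eqref{eq:wedge}, push forward, and apply
  the trace $R\pi_*\omega_\pi[m]\to\cO_Y$.

  Over $U$ the result takes $\pi^*\beta$ to $\beta$ times the trace of
  $\xi\cdot\pi_1^*\delta_1\cdots\pi_m^*\delta_m$. This class is pulled
  back along the proper birational map
  $\pi^{-1}(U)\to U\times(\mathbb{P}^1)^m$. Its trace is therefore, up
  to sign, the product of the residues of the forms
  $\dlog(z_{k+i}-z_{a_i})$ at $z_{k+i}=z_{a_i}$. This is $\pm1$, and we
  adjust the sign.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poles}]
  The inclusions of complexes
  $\Omega^\bullet_{Y'}(\log E_\sigma)\subset\Omega^\bullet_{Y'}(pE_\sigma)$
  give compatible maps
  \[
  F_*\Omega^\bullet_{Y'}(\log E_\sigma)\to
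  F_*\Omega^\bullet_{Y'}\otimes\cO(E_\sigma).
  \]
  Together with Lemma~\ref{lem:resolve} they yield
  \[
  F_*\Omega^\bullet_Y(\log D)\to R\pi_*F_*\cS^\bullet\cong
  R\pi_*F_*\operatorname{Tot}\cT^\bullet\to
  R\pi_*(F_*\Omega^\bullet_{Y'}\otimes\cK).
  \]
  Over $U$ this is pullback of forms. By hypothesis there is a morphism
  $F_*\Omega^\bullet_{Y'}\to\Omega^j_{Y'}[-j]$ that induces the Cartier
  isomorphism in degree $j$. Composing with it, and then with $\rho_j$,
  we obtain
  \[
  \psi_j:F_*\Omega^\bullet_Y(\log D)\to\Omega^j_Y(\log D)[-j].
  \]
  The Cartier isomorphism commutes with pullback, so $\psi_j$ induces
  the Cartier isomorphism in degree $j$ over $U$. As the sheaves are
  locally free, it does so over all of $Y$. Hence $\bigoplus_j\psi_j$
  is an isomorphism.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
By a \emph{monomial} we mean a formal product $\alpha^\mu$ of the
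differences $z_a-z_b$, with rational exponents of sum zero. Call a
nonzero regular form $\eta$ on $U$ \emph{positive} if there is a
monomial such that
\begin{align}\label{eq:positive}
  \ord_S\eta+\ord_S\alpha^\mu>0\qquad\text{for every boundary divisor
    $D_S$.}
\end{align}
These inequalities are strict, so they survive a small change of $\mu$,
and we may take $\lambda=-\mu$ generic. They then say that
$\eta\in P^j(\Delta_k,\lambda)$. It therefore suffices to find a
positive form of degree $k-2-r$.

We start with $k=p+3$ and $r=1$. Name the points
$0,1,t,y_1,\dots,y_p$. In the notation of \eqref{eq:G}, put
\begin{align}\label{eq:eta}
  \omega_i=i\,\omega(y_i,y_{i+1})-(i-1)\,\omega(y_i,y_{i-1}),\qquad
  \eta=\omega_1\wedge\dots\wedge\omega_p .
\end{align}
The terms that would involve $y_0$ and $y_{p+1}$ have coefficients $0$
and $p$, and are omitted. This is the only use of the characteristic.
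The two coefficients in $\omega_i$ add up to $1$, so
$\omega_i=dy_i-\theta(y_i)\,dt/\tau$, where $\theta$ is the vector
field given by
\[
\theta(t)=\tau,\qquad
\theta(y_i)=i\,G(y_i,y_{i+1})-(i-1)\,G(y_i,y_{i-1}).
\]
Since $\iota_\theta\omega_i=0$ for every $i$, we have
\begin{align}\label{eq:contract}
  \tau\,\eta=\iota_\theta(dt\wedge dy_1\wedge\dots\wedge dy_p).
\end{align}
In particular $\eta\ne0$.

\begin{remark}
  The field $\theta$ couples nearest neighbors on a path, with
  coefficients linear in the position. This is the familiar shape of a
  master symmetry of a lattice of Volterra type; see \cite{asy}. In
  characteristic zero the coefficients vanish at only one link, so the
  path can end on only one side. In characteristic $p$ it ends on both.
\end{remark}

The monomial will be built from the units
\[
v=\prod_{i=1}^p\frac{\tau}{Q(y_i)^3},\qquad
u_{ij}=\frac{(y_i-y_j)^{12}\,\tau^2}{Q(y_i)^3\,Q(y_j)^3}\quad(i<j).
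\]
The symmetric group $\mathfrak{S}_4$ acts on $\Mbar_{0,p+4}$ by
permuting the four marked points $0,1,t,\infty$, which we call the
\emph{hubs}.

\begin{lemma}\label{lem:symmetry}
  The functions $u_{ij}$ and the tensor $v\,\eta^{\otimes6}$ are
  invariant, up to sign, under $\mathfrak{S}_4$.
\end{lemma}
\begin{proof}
  The group is generated by the three substitutions below, each applied
  to all the $y_i$ at once. They multiply our expressions by the
  following factors.
  \[
  \begin{array}{c|cccc}
    (y,t)\mapsto & \omega(y,y') & Q(y) & \tau & y-y'\\ \hline
    (1-y,\,1-t) & -1 & -1 & 1 & -1\\
    (1/y,\,1/t) & -y^{-2} & y^{-4}t^{-1} & -t^{-3} & -(yy')^{-1}\\
    (y/t,\,1/t) & t^{-1} & t^{-3} & -t^{-3} & t^{-1}
  \end{array}
  \]
  The entries follow by direct substitution. For the first entry of the
  last row one uses the identity
  \[
  (t-1)(y-y')+(y-t)(1-y')=(y-1)(t-y').
  \]
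  The factor for $\omega(y,y')$ does not depend on $y'$, so $\omega_i$
  is multiplied by the same factor with $y=y_i$. The table now shows
  that $u_{ij}$ and $\tau\,Q(y_i)^{-3}\omega_i^{\otimes6}$ are invariant
  up to sign.
\end{proof}

A boundary divisor splits the marked points into two sides, and one
side has at most two hubs. By Lemma~\ref{lem:symmetry} we need only
consider the sets $S$ whose hubs are $\emptyset$, $\{0\}$ or $\{0,t\}$.
Here we name the elements of $S$ by the corresponding points. Put
\[
I=\{i:y_i\in S\},\qquad s=|I|,\qquad
\nu(S)=\ord_S\eta+\tfrac16\ord_Sv.
\]

\begin{lemma}\label{lem:nu}
  Let $S$ be such a set. Then $\nu(S)\ge0$. The inequality is strict
  unless $S$ has no hubs or $S=\{0,y_i,y_{i+1}\}$ for some $i$.
\end{lemma}
\begin{proof}
  By \eqref{eq:contract} and Lemma~\ref{lem:orders},
  \begin{align}\label{eq:bound}
    \ord_S\eta\ge|S|-1+\ord_S\theta-\ord_S\tau .
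  \end{align}

  \emph{First suppose that $S$ has no hubs.} Then $|S|=s\ge2$, and
  $\tau$ and $v$ have order zero. Each $\theta(y_i)$ has order at least
  $-1$, so $\ord_S\theta\ge-2$. This gives $\nu(S)\ge0$ when $s\ge3$.
  For $s=2$ we need $\ord_S\theta\ge-1$, which holds if $\theta$ takes
  the difference of the two points of $S$ to a function of order at
  least zero. That is clear if their indices are not consecutive. If
  $I=\{i,i+1\}$, then $\theta(y_i-y_{i+1})$ is the sum of
  \[
  i\,\bigl(G(y_i,y_{i+1})+G(y_{i+1},y_i)\bigr)
  \]
  and of terms of order at least zero. The displayed term is a
  polynomial, by the second formula for $G$ in \eqref{eq:G}.

  \emph{Next suppose that the only hub in $S$ is $0$.} Then $|S|=s+1$,
  $\ord_S\tau=0$ and $\ord_Sv=-3s$. Every $G(y_i,y_j)$ has order at
  least zero, so $\ord_S\theta\ge-1$ and $\nu(S)\ge s/2-1$. This is
  positive for $s\ge3$ and is zero for $s=2$. If $I$ has no two
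  consecutive elements we can do better. The order of $G(y_i,y_j)$ is
  one when $i\in I$ and $j\notin I$, so $\theta(y_i)$ has order at least
  one for each $i\in I$. Hence $\ord_S\theta\ge0$ and
  $\nu(S)\ge s/2>0$.

  \emph{Finally suppose that the hubs in $S$ are $0$ and $t$.} Then
  $|S|=s+2$, $\ord_S\tau=1$ and $\ord_Sv=p-6s$. The ratio
  $(t-y_j)/(y_i-y_j)$ always has order at least zero. So every
  $\theta(y_i)$ has order at least zero, and has order at least one if
  $i\in I$. Also $\theta(t)$ has order one. Hence $\ord_S\theta\ge0$, and
  \eqref{eq:bound} gives
  \[
  \nu(S)\ge s+\tfrac16(p-6s)=p/6>0.\qedhere
  \]
\end{proof}

\begin{proposition}\label{prop:positive}
  The form $\eta$ of \eqref{eq:eta} is positive.
\end{proposition}
\begin{proof}
  Let $g_i$ be the integer $i(p-i)$, so that $g_0=g_p=0$, and put
  \[
  w=\prod_{i=1}^{p-1}u_{i,i+1}^{\,g_i},\qquad w'=\prod_{i<j}u_{ij}.
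  \]
  Let $S=\{0,y_i,y_{i+1}\}$. Along $D_S$, the function $u_{j,j+1}$ has
  order $6$ if $j=i$, order $-3$ if $j=i\pm1$, and order zero
  otherwise. Therefore
  \[
  \ord_Sw=3(2g_i-g_{i-1}-g_{i+1})=6.
  \]
  If instead $S$ has no hubs, then $u_{ij}$ has order $12$ when
  $i,j\in I$ and order zero otherwise. So in that case $\ord_Sw\ge0$ and
  $\ord_Sw'>0$.

  By Lemma~\ref{lem:nu}, for small rational $\epsilon>0$ the number
  $\nu(S)+\epsilon\ord_Sw$ is positive when $S$ has a hub and is
  nonnegative when it has none. Adding $\epsilon'\ord_Sw'$, with
  $0<\epsilon'\ll\epsilon$, makes it positive in all cases. By
  Lemma~\ref{lem:symmetry}, the monomial
  $v^{1/6}w^\epsilon(w')^{\epsilon'}$ satisfies \eqref{eq:positive} along
  every boundary divisor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Fix the points $0,1,\infty$. Divide the other $k-2$ points into $r$
  blocks of size $p+1$ and some blocks of size one. Forgetting the
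  points outside each block defines a birational morphism
  \[
  g:Y_k\to Z=(\Mbar_{0,p+4})^r\times(\Mbar_{0,4})^{k-2-r(p+1)}.
  \]
  On each of the first $r$ factors we have the positive $p$-form of
  Proposition~\ref{prop:positive}. On $\Mbar_{0,4}$, with coordinate
  $z$, the form $dz$ is positive, because $(z(z-1))^{-2/3}dz$ has order
  $1/3$ at each of $0,1,\infty$. Let $\eta'$ be the exterior product of
  these forms and let $\alpha^\mu$ be the product of their monomials.
  The degree of $\eta'$ is $k-2-r$.

  Locally on $Z$, the product $\alpha^\mu\eta'$ is a logarithmic form
  multiplied by powers of units and by positive powers of the equations
  of all the boundary components. Logarithmic forms pull back to
  logarithmic forms. Hence $\ord_S(\alpha^\mu\eta')\ge0$ for every
  boundary divisor $D_S$ of $Y_k$, and the inequality is strict if $g$
  maps $D_S$ into the boundary of $Z$.

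  Let $f$ be the product of the differences of points in distinct
  blocks. It is regular on the interior of $Z$, and $g$ is an
  isomorphism from $U$ onto the part of that interior where $f\ne0$. As
  $g$ is separated and $U$ is dense, no boundary point of $Y_k$ maps to
  $g(U)$. So $\ord_Sf>0$ for each of the remaining divisors $D_S$.
  Multiplying $\alpha^\mu$ by a small positive power of $f$ shows that
  $\eta'$ is positive.
\end{proof}

\end{document}
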